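\documentclass[12pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amssymb,amsmath}

\newcommand{\dslash}{/\hspace{-2.5pt}/}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\title{The optimal cotype of a bilipschitz invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The quotient of a Hilbert space by a group of isometries need not admit a bilipschitz embedding into a Hilbert space, or even into a Banach space of nontrivial type.
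We show that it always embeds isometrically into a Banach space of cotype $q$, for every $q>4$, and that the exponent $4$ cannot be lowered.
The same holds for quadratic Wasserstein spaces.
\end{abstract}

\section{Introduction}

Let $G$ be a group of isometries of a Hilbert space $V$, and let $V\dslash G$ be the metric space of orbit closures.
Cahill, Iverson, and Mixon~\cite{CIM} asked when $V\dslash G$ has a bilipschitz embedding into a Hilbert space.
Such an embedding exists whenever $V$ is finite dimensional, but it is now known not to exist for several basic models of data:

\medskip
\noindent
\textbf{Signals.}
Sequences up to time delay form the space $\ell^2(\Z)/\Z$, which has no such embedding~\cite{DR}.

\medskip
\noindent
\textbf{Point clouds.}
Unordered clouds of arbitrary size form the space $\ell^2(\mathbb{N};\R^3)\dslash S_\infty$, which has no such embedding either~\cite{CIM}.

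\medskip
\noindent
\textbf{Probability measures.}
Random vectors in $\R^3$ up to rearrangement of the sample space form the Wasserstein space $\mathcal{P}_2(\R^3)$, which does not even embed coarsely into a Hilbert space~\cite{ANN}.

\medskip

At the other extreme, every separable metric space embeds isometrically into $\ell^\infty$.
This leaves the question of how close to a Hilbert space the target of a bilipschitz invariant can be, if we make no assumption on the group.
The standard measures of closeness are \textit{type} and \textit{cotype}.
A Banach space is isomorphic to a Hilbert space precisely when it has both type $2$ and cotype $2$~\cite{Kwapien}, and it has no finite cotype precisely when it contains uniform copies of every $\ell^\infty_n$~\cite{MP}.
Our main result answers the question in these terms, apart from the single value $q=4$.

\begin{theorem}
\label{thm.main}
The following hold.
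\begin{itemize}
\item[(a)]
Let $q>4$.
For every real Hilbert space $V$ and every group $G$ of surjective isometries of $V$, the space $V\dslash G$ embeds isometrically into a Banach space of cotype $q$, with cotype constant depending only on $q$.
\item[(b)]
Neither $\ell^2(\Z)/\Z$ nor $\ell^2(\mathbb{N};\R^3)\dslash S_\infty$ has a bilipschitz embedding into a Banach space that has cotype $q<4$, or into one that has nontrivial type.
\end{itemize}
\end{theorem}

Part (a) covers all of the examples above, as well as all flat tori and all spaces of weighted graphs up to relabeling, with one constant that is independent of the dimension and the group.
The target is infinite dimensional, and we make no claim about computing the embedding efficiently.

Section~\ref{sec.general} states a version of Theorem~\ref{thm.main}(a) for quotients of uniformly smooth Banach spaces and applies it to $p$-Wasserstein spaces.
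Sections~\ref{sec.smooth} and~\ref{sec.scales} prepare two tools, namely, smooth invariant functions at any given scale and a norm that controls sums of derivatives over many scales.
Section~\ref{sec.cotype} combines them to build a feature space of finite cotype, and Section~\ref{sec.isometric} shows that the orbit space sits in it without distortion.
Section~\ref{sec.sharp} proves Theorem~\ref{thm.main}(b).

\subsection{Related work}

We group earlier results by the kind of target they allow, and then we credit the ideas used in our proofs.

\subsubsection{Hilbert space targets}

Finite-dimensional orbit spaces have finite Euclidean distortion~\cite{EB,Zolotov,BDMQV}, but there is no bound that is independent of the dimension.
Khot and Naor~\cite{KN} found $n$-dimensional flat tori of Euclidean distortion $\Omega(\sqrt{n})$.
Das and Rosendal~\cite{DR} recently placed the finite subsets of these tori inside $\ell^2(\Z)/\Z$, thereby solving the problem on translation quotients posed in~\cite{CIM}.

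\subsubsection{Banach space targets}

Andoni, Naor, and Neiman~\cite{ANN} proved that $\mathcal{P}_2(\R^3)$ contains the square root of every finite metric space almost isometrically.
They deduced that it has no coarse or uniform embedding into a Banach space of nontrivial type, and so the assertion about type in Theorem~\ref{thm.main}(b) is essentially theirs in the case of point clouds.
They also noted that the sharp metric cotype conjecture of Mendel and Naor~\cite{MN} would extend this conclusion to every target of finite cotype.

That expectation was recently overturned by~\cite{Universal}, which constructs a Banach space of finite cotype containing every separable metric space coarsely and uniformly.
This is the closest result to ours.
It does not provide bilipschitz embeddings, and no theorem about all metric spaces can, since a Banach space containing every finite metric space with bounded distortion has no finite cotype~\cite{Ribe,MP}.
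In another direction, Letrouit and M\'erigot~\cite{LM} obtained bi-H\"older embeddings of large subsets of Wasserstein spaces into Banach spaces of nontrivial type.
We are not aware of an earlier bilipschitz embedding of any of our three examples into a Banach space of finite cotype.

\subsubsection{Sources of the method}

Our feature space is dual to a space of test functions, like a Lipschitz-free space~\cite{GK}.
We prove cotype by truncating random sums of test functions, a strategy familiar from Bourgain's work on $L^1/H^1$~\cite{Bourgain}.
The truncation is of Whitney type~\cite{Whitney,AF}.
The smoothing in Section~\ref{sec.smooth} is a variant of Lasry--Lions regularization~\cite{LL,Cepedello} and of Ilmanen's insertion lemma~\cite{Ilmanen}.
The norm in Section~\ref{sec.scales} is modeled on the nonreflexive spaces of type $2$ due to James~\cite{James} and Pisier and Xu~\cite{PX}.
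The lower bound in Section~\ref{sec.sharp} adapts the smoothing arguments of~\cite{MN,GMN}.

\section{Quotients of uniformly smooth spaces}
\label{sec.general}

All Banach spaces are real, and $\varepsilon_1,\varepsilon_2,\ldots$ denote independent uniform signs.
A Banach space has \textbf{type} $r\in(1,2]$, respectively \textbf{cotype} $q\in[2,\infty)$, if there is a constant $C$ such that every finite sequence of vectors satisfies
\[
\E\Big\|\sum_i\varepsilon_ix_i\Big\|\leq C\Big(\sum_i\|x_i\|^r\Big)^{1/r},
\qquad\text{respectively}\qquad
\Big(\sum_i\|x_i\|^q\Big)^{1/q}\leq C\,\E\Big\|\sum_i\varepsilon_ix_i\Big\|.
\]
\textbf{Nontrivial type} means type $r$ for some $r>1$.
We use \textbf{Kahane's inequality}, which says that in any normed space, the $L^p$ norm of the random variable $\|\sum_i\varepsilon_ix_i\|$ is at most $C_p$ times its mean for each $p<\infty$; see~\cite{AK}.

Given $s\in(1,2]$, a Banach space $E$ is \textbf{$s$-smooth} if there is a constant $K$ such that
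\begin{equation}
\label{eq.smooth}
\|x+v\|^s+\|x-v\|^s\leq 2\|x\|^s+K\|v\|^s
\qquad\forall x,v\in E.
\end{equation}
Let $G$ be a group of surjective isometries of $E$.
These are affine by the Mazur--Ulam theorem.
As in~\cite{CIM}, the \textbf{metric quotient} $E\dslash G$ consists of the orbit closures $[x]:=\overline{G\cdot x}$ with distance
\[
d([x],[y]):=\inf_{g\in G}\|x-gy\|.
\]
An invariant Lipschitz function on $E$ descends to $E\dslash G$ with the same Lipschitz constant, and we do not distinguish between the two functions.

\begin{theorem}
\label{thm.general}
Suppose $E$ is $s$-smooth, $E^*$ has type $r$, and
\[
q>q_*:=\max\Big\{\frac{2s}{s-1},\ \frac{r}{r-1}\Big\}.
\]
Then for every group $G$ of surjective isometries of $E$, the space $E\dslash G$ embeds isometrically into a Banach space of cotype $q$.
The cotype constant depends only on $q$, $s$, $K$, $r$, and the type constant of $E^*$.
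\end{theorem}

Theorem~\ref{thm.main}(a) is the case $s=r=K=2$.
We record two more consequences before turning to the proof.

\begin{corollary}
\label{cor.wasserstein}
Let $H$ be a separable Hilbert space and $1<p<\infty$.
The $p$-Wasserstein space $\mathcal{P}_p(H)$ embeds isometrically into a Banach space of cotype $q$ for every $q>\max\{\frac{2p}{p-1},4,p\}$.
\end{corollary}

\begin{proof}
Let the measure-preserving automorphisms of $[0,1]$ act on $E:=L^p([0,1];H)$.
For simple functions, the quotient distance equals the Wasserstein distance between their laws, since every coupling is realized by a rearrangement.
By density, $E\dslash G$ is isometric to $\mathcal{P}_p(H)$.
Now $E$ is isometric to a subspace of an $L^p$ space, so it is $\min\{p,2\}$-smooth~\cite{BCL}, and $E^*$ has type $\min\{\frac{p}{p-1},2\}$.
Apply Theorem~\ref{thm.general}.
\end{proof}

We will see in Section~\ref{sec.sharp} that this exponent is optimal when $p\leq2$ and $\dim H\geq3$.

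\begin{corollary}
\label{cor.superreflexive}
Every quotient of a superreflexive Banach space by a group of surjective isometries has a bilipschitz embedding into a Banach space of finite cotype.
\end{corollary}

\begin{proof}
By Pisier's renorming theorem~\cite{Pisier}, $E^*$ has nontrivial type and an equivalent norm with $|\phi+\psi|^t+|\phi-\psi|^t\geq2|\phi|^t+c|\psi|^t$ for some $t\geq2$ and $c>0$.
Take the supremum of $|\phi\circ L|$ over the linear parts $L$ of members of $G$.
This is another equivalent norm, and it satisfies the same inequality with a smaller $c$.
The corresponding norm on $E$ is $\frac{t}{t-1}$-smooth by duality~\cite{BCL}, and $G$ acts on it by isometries.
Apply Theorem~\ref{thm.general}.
\end{proof}

Some hypothesis beyond cotype is needed here: $\ell^1$ has cotype $2$, but its quotient by a suitable group of translations is $c_0$.

In Sections~\ref{sec.smooth}--\ref{sec.isometric}, we fix $E$, $G$, and $q$ as in Theorem~\ref{thm.general} and put $\gamma:=s-1$.
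We also fix $q_0\in(q_*,q)$ and $\beta>0$ such that
\begin{equation}
\label{eq.eta}
\eta:=\min\Big\{\frac12-\frac{s}{\gamma q_0},\ \ 1-\frac1{q_0}-\frac1r-2\beta\Big\}>0.
\end{equation}
Constants implied by $\lesssim$ depend only on the parameters listed in Theorem~\ref{thm.general}.

\section{Smooth invariants}
\label{sec.smooth}

A bilipschitz invariant typically cannot be differentiable~\cite{CIM}, but smooth invariants suffice at any one scale.

\begin{example}
Let $G=\{\pm\operatorname{id}\}$ act on $\R$.
The invariant $|x|$ embeds the quotient isometrically and has a kink at the origin.
Rounding the kink on $[-h,h]$ gives an invariant whose derivative is $(1/h)$-Lipschitz and that preserves every distance up to an additive error of $h$.
\end{example}

To do the same in general, write $\Delta_vf(x):=f(x+v)+f(x-v)-2f(x)$ for $f\colon E\to\R$.
We say $f$ is \textbf{$A$-concave} if $\Delta_vf(x)\leq A\|v\|^s$ for all $x,v\in E$, \textbf{$A$-convex} if $-f$ is $A$-concave, and \textbf{$A$-flat} if it is both.
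A real-valued infimum of $A$-concave functions is $A$-concave, and similarly for suprema of $A$-convex functions.
For Fr\'echet differentiable $f$, put
\[
|Df|_\gamma:=\sup_{x\neq y}\frac{\|Df(x)-Df(y)\|}{\|x-y\|^\gamma}.
\]
The following is well known, and we include a proof in the appendix.

\begin{proposition}
\label{prop.flat}
A Lipschitz $A$-flat function $f$ is differentiable with $|Df|_\gamma\lesssim A$.
Conversely, a differentiable function $f$ with $|Df|_\gamma<\infty$ is $2|Df|_\gamma$-flat.
\end{proposition}

\begin{lemma}
\label{lem.envelope}
Suppose $f$ is invariant, $1$-Lipschitz, and $A$-concave, and that it has an $A$-convex minorant.
Then the supremum $f^A$ of all such minorants is invariant, $1$-Lipschitz, and $A$-flat.
\end{lemma}

\begin{proof}
The function $\phi:=f^A$ is itself an $A$-convex minorant of $f$.
For each $g\in G$ and $v\in E$, so are
\[
\phi\circ g,
\qquad
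\phi(\cdot+v)-\|v\|,
\qquad
\tfrac12\big(\phi(\cdot+v)+\phi(\cdot-v)-A\|v\|^s\big).
\]
Hence each of these is at most $\phi$.
This gives invariance, the Lipschitz bound, and $A$-concavity, respectively.
\end{proof}

Given a nonempty set $F\subseteq E$ and $h>0$, define the \textbf{rounded distance}
\[
\rho_{F,h}:=\varphi_h(\dist(\cdot,F)),
\qquad
\varphi_h(t):=\left\{\begin{array}{cl}
h+(t^s-h^s)/(sh^\gamma)&\text{if }t\leq h\\
t&\text{if }t\geq h.
\end{array}\right.
\]
Then $\rho_{F,h}$ is $1$-Lipschitz, and it lies between $\dist(\cdot,F)$ and $\max\{\dist(\cdot,F),h\}$.
It is also $Kh^{-\gamma}$-concave.
Indeed, $\dist(\cdot,F)^s$ is $K$-concave by~\eqref{eq.smooth}, while $\varphi_h(t)$ is a concave increasing function of $t^s$ with slope at most $h^{-\gamma}$.

We call a differentiable invariant function $\chi\colon E\to[0,1]$ a \textbf{cutoff at scale $h$} if $\|D\chi\|\lesssim h^{-1}$ and $|D\chi|_\gamma\lesssim h^{-s}$.
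Note that $D\chi$ vanishes wherever $\chi$ equals $0$ or $1$.

\begin{lemma}
\label{lem.cutoff}
For each nonempty invariant set $F$ and $h>0$, there is a cutoff at scale $h$ that equals $1$ where $\dist(\cdot,F)\leq h$ and equals $0$ where $\dist(\cdot,F)\geq2h$.
\end{lemma}

\begin{proof}
Put $f:=\rho_{F,h/4}$ and $A:=K(h/4)^{-\gamma}$.
For each $z\in E$, the function $f(z)-\rho_{\{z\},h/4}$ is an $A$-convex minorant of $f$ whose value at $z$ is at least $f(z)-h/4$.
Thus $|f^A-\dist(\cdot,F)|\leq h/4$.
Fix a smooth $\theta\colon\R\to[0,1]$ that equals $1$ on $(-\infty,\frac54]$ and $0$ on $[\frac74,\infty)$, and take $\chi:=\theta(f^A/h)$.
The derivative bounds follow from Lemma~\ref{lem.envelope}, Proposition~\ref{prop.flat}, and the chain rule.
\end{proof}

Finally, we call a differentiable invariant function $f$ \textbf{regular at scale $h$} if $|f|\lesssim h$, $\|Df\|\lesssim1$, and $|Df|_\gamma\lesssim h^{-\gamma}$.

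\begin{lemma}
\label{lem.product}
Let $\chi$ be a cutoff at scale $h$, and let $f$ be invariant and differentiable with $|Df|_\gamma\lesssim h^{-\gamma}$.
If $|f|\lesssim h$ and $\|Df\|\lesssim1$ wherever $\chi\neq0$, then $\chi f$ is regular at scale $h$.
\end{lemma}

\begin{proof}
The derivative $\chi Df+fD\chi$ vanishes where $\chi=0$ and has norm $\lesssim1$ elsewhere.
It therefore suffices to check the H\"older bound when $\|x-y\|\leq h$ and $\chi(x)\neq0$.
On the segment from $x$ to $y$, we have $\|Df\|\lesssim1$, and hence $|f|\lesssim h$.
The product rule then gives
\[
\|D(\chi f)(x)-D(\chi f)(y)\|
\lesssim\frac{\|x-y\|}{h}+\Big(\frac{\|x-y\|}{h}\Big)^\gamma
\lesssim h^{-\gamma}\|x-y\|^\gamma.
\qedhere
\]
\end{proof}

\section{Adding derivatives across scales}
\label{sec.scales}

Our test functions will be sums of smooth invariants at different scales.
At each point, their derivatives form a finitely supported sequence $\xi\colon\Z\to E^*$.
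We need a norm on such sequences that controls their sum and that exhibits cancellation in random sums.

\begin{example}
The norm $(\sum_j\|\xi_j\|^2)^{1/2}$ does not control $\sum_j\xi_j$.
The norms $\sum_j\|\xi_j\|$ and
\[
\|\xi\|_{\max}:=\max_{J\in\Z}\Big\|\sum_{j\geq J}\xi_j\Big\|
\]
do control it, but neither has nontrivial type.
The norm defined next lies between these last two.
\end{example}

Let $\mathcal{A}$ be the set of finite sums $\xi=\sum_{n\geq0}\xi^n$ in which $\xi^n$ has at most $2^n$ nonzero terms and
\[
\sum_{n\geq0}\big(2^{\beta n}\|\xi^n\|_{\max}\big)^r\leq1.
\]
Let $\|\cdot\|_\beta$ be the Minkowski functional of the convex hull of $\mathcal{A}$.

\begin{lemma}
\label{lem.james}
The functional $\|\cdot\|_\beta$ is a norm with the following properties.
\begin{itemize}
\item[(a)]
$\|\xi\|_{\max}\lesssim\|\xi\|_\beta\leq\sum_j\|\xi_j\|$.
\item[(b)]
It does not increase if we shift the index, apply one linear isometry to every term, or replace all terms below a given index by zero.
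\item[(c)]
If $\xi^{(1)},\ldots,\xi^{(k)}$ have norm at most $1$, then $\E\|\sum_i\varepsilon_i\xi^{(i)}\|_\beta\lesssim k^{1/r+2\beta}$.
\end{itemize}
\end{lemma}

\begin{proof}
The set $\mathcal{A}$ is symmetric, its members satisfy $\|\xi\|_{\max}\leq\sum_n2^{-\beta n}$, and it contains every sequence whose only nonzero term is a unit vector.
This shows that $\|\cdot\|_\beta$ is a norm satisfying (a).
Each operation in (b) maps $\mathcal{A}$ into itself.

For (c), we may assume by convexity that each $\xi^{(i)}=\sum_n\xi^{i,n}$ belongs to $\mathcal{A}$.
Put
\[
\zeta^n:=\sum_i\varepsilon_i\xi^{i,n},
\qquad
\sigma_n:=2^{\beta n}\Big(\sum_i\|\xi^{i,n}\|_{\max}^r\Big)^{1/r},
\qquad\text{so that}\qquad
\sum_n\sigma_n^r\leq k.
\]
The sequence $\zeta^n$ is supported in a deterministic set $I_n$ of size at most $k2^n$.
For $J\in I_n$, let $P_n(J):=\sum_{j\geq J}\zeta^n_j$, and fix $p:=\max\{2,\beta^{-1}+\beta^{-2}\}$.
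The triangle inequality, the type of $E^*$, and Kahane's inequality give
\begin{equation}
\label{eq.tails}
\|P_n(J)\|\leq k2^{-\beta n}\sigma_n,
\qquad
\big(\E\|P_n(J)\|^p\big)^{1/p}\lesssim2^{-\beta n}\sigma_n.
\end{equation}

A sequence supported in $I_n$ is determined by its tail sums at the points of $I_n$, and these may be prescribed arbitrarily.
Its norm $\|\cdot\|_{\max}$ is the largest norm of these tail sums, and if at most $M$ of them are nonzero, then the sequence has at most $2M$ nonzero terms.
Put
\[
\kappa:=\lceil\log_2k\rceil,
\qquad
\ell:=\lceil\kappa/\beta\rceil,
\qquad
M_n:=\lfloor2^{n-\ell-1}\rfloor.
\]
Split $\zeta^n=\hat\zeta^n+\check\zeta^n$, where $\hat\zeta^n$ keeps the $M_n$ largest of the tail sums $P_n(J)$ (or all of them, if there are fewer) and replaces the others by zero.

We have $\hat\zeta^n=0$ for $n\leq\ell$.
For $n>\ell$, it has at most $2^{n-\ell}$ nonzero terms, and $2^{\beta(n-\ell)}\|\hat\zeta^n\|_{\max}\leq\sigma_n$ by~\eqref{eq.tails}.
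Hence $\|\sum_n\hat\zeta^n\|_\beta\leq k^{1/r}$.

Meanwhile, $\check\zeta^n$ has at most $2^{n+\kappa}$ nonzero terms, and
\[
\|\check\zeta^n\|_{\max}^p\leq\frac{1}{M_n+1}\sum_{J\in I_n}\|P_n(J)\|^p,
\qquad
\frac{|I_n|}{M_n+1}\leq k2^{\ell+1}\lesssim k^{1+1/\beta}\leq k^{\beta p}.
\]
By~\eqref{eq.tails}, $(\E\|\check\zeta^n\|_{\max}^r)^{1/r}\lesssim k^\beta2^{-\beta n}\sigma_n$.
Therefore
\[
\E\Big\|\sum_n\check\zeta^n\Big\|_\beta^r
\leq\sum_n2^{r\beta(n+\kappa)}\,\E\|\check\zeta^n\|_{\max}^r
\lesssim k^{2\beta r}\sum_n\sigma_n^r
\leq k^{2\beta r+1}.
\]
Adding the two estimates proves (c).
\end{proof}

\section{A feature space of finite cotype}
\label{sec.cotype}

The following informal calculation explains the exponent in Theorem~\ref{thm.main}.

\begin{example}
Take $k$ functions on a Hilbert space whose values, gradients, and Hessians are bounded by $1$, and add them with random signs.
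At a given point, the value and gradient of the sum typically have size $k^{1/2}$.
For the Hessian, we only know the bound $k$, since the operator norm has no type.
A function of height $k^{1/2}$ with Hessian $k$ looks like $k^{3/4}$ times a bump of slope $1$ and width $k^{-1/4}$.
So if test functions may live at any scale, then we can hope to replace the sum by a test function of norm $k^{3/4}$.
This growth rate is dual to cotype $4$.
\end{example}

\begin{definition}
An \textbf{expansion} is a finitely supported sequence $u=(u_j)_{j\in\Z}$ of differentiable invariant functions $E\to\R$ for which $u_j$ and $Du_j$ are bounded and $|Du_j|_\gamma<\infty$.
We write $\Sigma u:=\sum_ju_j$ and
\[
a(u,x):=\Big(\sum_j4^{-j}u_j(x)^2\Big)^{1/2},
\qquad
b(u,x):=\big\|(Du_j(x))_j\big\|_\beta,
\qquad
c(u):=\sup_j2^{j\gamma}|Du_j|_\gamma,
\]
\[
N(u):=\max\Big\{\sup_xa(u,x),\ \sup_xb(u,x),\ c(u)\Big\}.
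\]
\end{definition}

Then $N$ is a norm on expansions.
By Lemma~\ref{lem.james}, the functions $a(u,\cdot)$ and $b(u,\cdot)$ are continuous and invariant, and
\begin{equation}
\label{eq.lip}
\Lip(\Sigma u)\lesssim N(u).
\end{equation}
Let $\mathcal{M}$ be the space of finitely supported signed measures on $E\dslash G$ of total mass zero.
Write $\mu(f)$ for the integral of $f$ against $\mu$, and define a seminorm on $\mathcal{M}$ by
\[
\|\mu\|_0:=\sup\{\mu(\Sigma u):N(u)\leq1\}.
\]
This is finite by~\eqref{eq.lip}.

\begin{theorem}
\label{thm.cotype}
For all $\mu_1,\ldots,\mu_k\in\mathcal{M}$, it holds that
\[
\Big(\sum_i\|\mu_i\|_0^q\Big)^{1/q}\lesssim\E\Big\|\sum_i\varepsilon_i\mu_i\Big\|_0.
\]
\end{theorem}

A random sum of expansions is likely to be small at any given point, but it may well be large somewhere.
The next lemma removes the large part and leaves the rest untouched.

\begin{lemma}[truncation]
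\label{lem.truncation}
Let $u$ be an expansion with $c(u)\leq1$, and put
\[
F:=\{x\in E:a(u,x)\leq1,\ b(u,x)\leq1\}.
\]
There is an expansion $t$ with $N(t)\lesssim1$ such that $t_j=u_j$ and $Dt_j=Du_j$ on $F$ for every $j$.
\end{lemma}

\begin{proof}
The set $F$ is closed and invariant.
If it is empty, take $t=0$.
Otherwise, let $\chi_j$ be the cutoff that Lemma~\ref{lem.cutoff} provides for $F$ at scale $2^j$, and put $t_j:=\chi_ju_j$.
Then $t_j=u_j$ in a neighborhood of $F$.

For $z\in F$, we have $|u_j(z)|\leq2^j$ and $\|Du_j(z)\|\lesssim1$.
Since $c(u)\leq1$, every $x$ with $\|x-z\|\leq2^{j+2}$ satisfies
\begin{equation}
\label{eq.taylor}
\|Du_j(x)-Du_j(z)\|\leq\big(2^{-j}\|x-z\|\big)^\gamma,
\qquad
|u_j(x)-u_j(z)|\lesssim\|x-z\|.
\end{equation}
By Lemma~\ref{lem.product}, $t_j$ is therefore regular at scale $2^j$.
In particular, $c(t)\lesssim1$.

It remains to bound $a(t,x)$ and $b(t,x)$ for $x\notin F$.
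Choose $J$ with $2^J<\dist(x,F)\leq2^{J+1}$ and $z\in F$ with $\|x-z\|\leq2^{J+2}$.
At $x$, the value and derivative of $t_j$ vanish when $j<J$, and they agree with those of $u_j$ when $j>J$.
We compare the terms with $j>J$ to their counterparts at $z$ using~\eqref{eq.taylor} and Lemma~\ref{lem.james}(a) and (b):
\begin{align*}
a(t,x)&\leq a(u,z)+2^{-J}|t_J(x)|+\sum_{j>J}2^{-j}|u_j(x)-u_j(z)|\lesssim1+\sum_{j>J}2^{J-j}\lesssim1,\\
b(t,x)&\leq b(u,z)+\|Dt_J(x)\|+\sum_{j>J}\|Du_j(x)-Du_j(z)\|\lesssim1+\sum_{j>J}2^{(J-j)\gamma}\lesssim1.
\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.cotype}]
Put $\lambda:=k^{1-1/q_0}$ and $R:=\E\|\sum_i\varepsilon_i\mu_i\|_0$.
We first show that
\begin{equation}
\label{eq.weak}
\sum_{i=1}^k\|\mu_i\|_0\lesssim\lambda R.
\end{equation}
Choose expansions $u^i$ with $N(u^i)\leq1$ and $\mu_i(\Sigma u^i)\geq\frac12\|\mu_i\|_0$.
Let $m$ be the least integer with $2^{m\gamma}\geq k^{1/q_0}$, and reindex by $v^i_j:=u^i_{j+m}$.
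Then $\Sigma v^i=\Sigma u^i$ and
\[
a(v^i,x)\leq2^m\leq2k^{1/(\gamma q_0)},
\qquad
b(v^i,x)\leq1,
\qquad
c(v^i)\leq2^{-m\gamma}\leq k^{-1/q_0}.
\]
Consider the random expansion
\[
w^\varepsilon:=\frac1\lambda\sum_i\varepsilon_iv^i.
\]
By the triangle inequality and~\eqref{eq.eta}, we have $c(w^\varepsilon)\leq1$ and $N(w^\varepsilon)\leq2k^{s/(\gamma q_0)}\leq2k^{1/2}$.
Let $F^\varepsilon$ and $t^\varepsilon$ be obtained by applying Lemma~\ref{lem.truncation} to $w^\varepsilon$.

Next, we show that any given point $x$ is very likely to belong to $F^\varepsilon$.
Orthogonality of the signs and Lemma~\ref{lem.james}(c) give
\[
\E\,a(w^\varepsilon,x)\leq\frac{2^mk^{1/2}}{\lambda}\leq2k^{s/(\gamma q_0)-1/2}\leq2k^{-\eta},
\qquad
\E\,b(w^\varepsilon,x)\lesssim\frac{k^{1/r+2\beta}}{\lambda}\leq k^{-\eta}.
\]
Kahane's inequality with exponent $3/\eta$ and Markov's inequality then yield
\begin{equation}
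\label{eq.rare}
\mathbb{P}\{x\notin F^\varepsilon\}\lesssim k^{-3}
\qquad\forall x\in E.
\end{equation}

It follows that truncation barely changes the correlation with each sign.
Specifically, put
\[
e^i:=v^i-\lambda\,\E[\varepsilon_it^\varepsilon]=\lambda\,\E[\varepsilon_i(w^\varepsilon-t^\varepsilon)].
\]
We always have $N(w^\varepsilon-t^\varepsilon)\lesssim k^{1/2}$, and the values and derivatives of $w^\varepsilon-t^\varepsilon$ vanish on $F^\varepsilon$.
Thus, $a(e^i,x)$ and $b(e^i,x)$ only receive contributions from the event $\{x\notin F^\varepsilon\}$.
Likewise, $De^i_j(x)-De^i_j(y)$ only receives contributions from the event that $x\notin F^\varepsilon$ or $y\notin F^\varepsilon$.
By~\eqref{eq.rare},
\[
N(e^i)\lesssim\lambda\cdot k^{1/2}\cdot k^{-3}\leq\frac1k.
\]
Since $N(t^\varepsilon)\lesssim1$ and $\|\mu_i\|_0\leq R$ for each $i$, we conclude that
\[
\frac12\sum_i\|\mu_i\|_0
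\leq\sum_i\mu_i(\Sigma v^i)
=\lambda\,\E\Big[\Big(\sum_i\varepsilon_i\mu_i\Big)(\Sigma t^\varepsilon)\Big]+\sum_i\mu_i(\Sigma e^i)
\lesssim\lambda R+R.
\]
This proves~\eqref{eq.weak}.

Finally, order the $\mu_i$ by decreasing seminorm and apply~\eqref{eq.weak} to the first $n$ of them.
Jensen's inequality gives $\E\|\sum_{i\leq n}\varepsilon_i\mu_i\|_0\leq R$, and so $\|\mu_n\|_0\lesssim n^{-1/q_0}R$.
Since $q>q_0$, we obtain $\sum_n\|\mu_n\|_0^q\lesssim R^q$.
\end{proof}

\section{Maps of distortion one}
\label{sec.isometric}

At this point, we already have a bilipschitz embedding.
Indeed, if $2^{j+1}\leq d([x],[y])<2^{j+2}$, then $2^j$ times the cutoff of $G\cdot x$ at scale $2^j$ is a one-term expansion of norm $\lesssim1$ whose values at $x$ and $y$ differ by $2^j$.
Together with~\eqref{eq.lip}, this shows that $\|\delta_{[x]}-\delta_{[y]}\|_0$ is comparable to $d([x],[y])$.
To remove the distortion, we need sharper test functions.

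\begin{lemma}
\label{lem.norming}
There is a constant $1\leq B\lesssim1$ such that for all $x,y\in E$,
\[
d([x],[y])=\sup\big\{\Sigma u(y)-\Sigma u(x):N(u)\leq B,\ \Lip(\Sigma u)\leq1\big\}.
\]
\end{lemma}

We obtain these by repeatedly sharpening a smooth invariant near an orbit.
By Proposition~\ref{prop.flat}, there is a constant $C_1\lesssim1$ such that $2^{j+1}\chi$ is $C_1\cdot2^{-j\gamma}$-flat whenever $\chi$ is a cutoff from Lemma~\ref{lem.cutoff} at scale $2^{j+1}$.
Put
\[
A_j:=\max\Big\{K,\frac{C_1}{1-2^{-\gamma}}\Big\}\cdot2^{-j\gamma},
\qquad\text{so that}\qquad
A_j\geq A_{j+1}+C_1\cdot2^{-j\gamma}.
\]

\begin{lemma}
\label{lem.sharpen}
Fix $x\in E$ and integers $I<J$, and put $F:=G\cdot x$.
Suppose $w$ is invariant, $1$-Lipschitz, and $A_J$-flat, with $w\leq\rho_{F,2^J}$.
Then there is an invariant $1$-Lipschitz function $\tilde w$ such that
\begin{itemize}
\item[(a)]
$\tilde w(x)\leq2^I$,
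\item[(b)]
$\tilde w=w$ where $\dist(\cdot,F)\geq2^{J+1}$, and
\item[(c)]
$\tilde w-w=\Sigma u$ for an expansion $u$ with $N(u)\lesssim1$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\rho_j:=\rho_{F,2^j}$, and let $\chi_j$ be the cutoff for $F$ at scale $2^j$ from Lemma~\ref{lem.cutoff}.
Starting from $w_J:=w$, we construct invariant, $1$-Lipschitz, $A_j$-flat functions $w_j\leq\rho_j$ for $j=J-1,\ldots,I$.
Given $w_{j+1}$, the function $f:=\min\{w_{j+1},\rho_j\}$ is invariant, $1$-Lipschitz, and $A_j$-concave.
Since $\rho_{j+1}-\rho_j\leq2^{j+1}\chi_{j+1}$, the $A_j$-convex function $w_{j+1}-2^{j+1}\chi_{j+1}$ is a minorant of $f$.
By Lemma~\ref{lem.envelope}, $w_j:=f^{A_j}$ has the required properties, and
\begin{equation}
\label{eq.step}
0\leq w_{j+1}-w_j\leq2^{j+1}\chi_{j+1}.
\end{equation}
Put $\tilde w:=w_I$.
Then (a) holds.
By~\eqref{eq.step}, $|\tilde w-w|\leq2^{J+1}$, and for each $I\leq j\leq J$, we have $\tilde w=w_j$ where $\dist(\cdot,F)\geq2^{j+1}$.
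In particular, (b) holds.

For (c), put $\omega:=\tilde w(x)$, so that $|\tilde w-\omega|\leq\dist(\cdot,F)$.
By (b),
\[
\tilde w-w
=\chi_I(\tilde w-\omega)+\sum_{j=I+1}^{J+1}(\chi_j-\chi_{j-1})(\tilde w-\omega)-\chi_{J+1}(w-\omega).
\]
Here, $\chi_j-\chi_{j-1}$ is a cutoff at scale $2^j$ that is nonzero only where $2^{j-1}<\dist(\cdot,F)<2^{j+1}$.
In the corresponding term, we may therefore replace $\tilde w$ by $w_{\max\{j-2,I\}}$.
Proposition~\ref{prop.flat} and Lemma~\ref{lem.product} now show that this term is regular at scale $2^j$, and that the first and last terms are regular at scales $2^I$ and $2^{J+1}$, respectively.
Form $u$ by placing each term at the index of its scale.
At any point, at most four terms have a nonzero value or derivative, and so $N(u)\lesssim1$ by Lemma~\ref{lem.james}(a).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem.norming}]
The supremum is at most $\ell:=d([x],[y])$, so we may assume $\ell>0$.
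Choose $J$ with $2^{J+3}\leq\ell<2^{J+4}$, and write $\rho_x:=\rho_{G\cdot x,2^J}$ and $\rho_y:=\rho_{G\cdot y,2^J}$.
Then $\rho_x+\rho_y\geq\ell$ by the triangle inequality, and so the $A_J$-concave function $\min\{\rho_x,\ell\}$ has the $A_J$-convex minorant $\max\{\ell-\rho_y,0\}$.
Lemma~\ref{lem.envelope} gives an invariant, $1$-Lipschitz, $A_J$-flat function $w$ with
\[
0\leq w\leq\ell,
\qquad
w\leq\rho_x,
\qquad
\ell-w\leq\rho_y.
\]
In particular, $w$ is regular at scale $2^J$.

Fix $I<J$.
Apply Lemma~\ref{lem.sharpen} to $w$ at $x$ and to $\ell-w$ at $y$, and call the results $w'$ and $w''$.
Put
\[
w^\star:=w+(w'-w)-\big(w''-(\ell-w)\big).
\]
Then $w^\star=\Sigma u$ for an expansion with $N(u)\lesssim1$.
Furthermore, $w^\star=w'$ where $\dist(\cdot,G\cdot y)>2^{J+1}$, and $w^\star=\ell-w''$ where $\dist(\cdot,G\cdot x)>2^{J+1}$.
These two open sets cover $E$, so $w^\star$ is locally $1$-Lipschitz, and hence $1$-Lipschitz.
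Finally, $w^\star(y)-w^\star(x)\geq\ell-2^{I+1}$.
Let $I\to-\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.general}]
Define a seminorm on $\mathcal{M}$ by
\[
\|\mu\|:=\sup\big\{\mu(\Sigma u):N(u)\leq B,\ \Lip(\Sigma u)\leq1\big\}.
\]
By~\eqref{eq.lip}, we have $\|\mu\|_0\lesssim\|\mu\|\leq B\|\mu\|_0$.
Let $X$ be the completion of $\mathcal{M}$ modulo the null space of this seminorm.
Then $X$ has cotype $q$ by Theorem~\ref{thm.cotype}, and the map $[x]\mapsto\delta_{[x]}-\delta_{[0]}$ is an isometric embedding by Lemma~\ref{lem.norming}.
\end{proof}

\section{Quotients by translation and permutation}
\label{sec.sharp}

Given $\alpha\in(0,1)$, a metric space is \textbf{$\alpha$-snowflake universal} if it contains $(M,d^\alpha)$ with uniformly bounded distortion as $(M,d)$ ranges over all finite metric spaces.
We first show that this property limits the cotype of a Banach space, and then we verify it for our examples.

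\begin{lemma}
\label{lem.snowflake}
An $\alpha$-snowflake universal Banach space has neither nontrivial type nor cotype $q<\frac{2}{1-\alpha}$.
\end{lemma}

\begin{proof}
Passing to an ultrapower preserves type and cotype.
We may therefore assume that our space $X$ admits a map $f\colon c_0\to X$ and a constant $L$ such that
\[
L^{-1}\|x-y\|_\infty^\alpha\leq\|f(x)-f(y)\|\leq\|x-y\|_\infty^\alpha
\qquad\forall x,y\in c_0.
\]
This is a coarse embedding.
Mendel and Naor~\cite{MN} proved that $c_0$ has no coarse embedding into a Banach space of nontrivial type, which gives the first claim.

Now suppose $X$ has cotype $q$ with constant $C$.
Restrict $f$ to $\R^k$, let $Z$ be a standard gaussian vector in $\R^k$, and put $\bar f(x):=\E f(x+Z)$.
Then
\[
\|\bar f(x)-f(x)\|\leq(\E\|Z\|_\infty)^\alpha\leq(2\log2k)^{\alpha/2},
\]
and $\bar f$ is continuously differentiable with $D\bar f(x)v=\E[\langle Z,v\rangle f(x+Z)]$.
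Given $v\in\{\pm1\}^k$, write $Z=Z'+\tau v/\sqrt{k}$, where $Z'\perp v$ and $\tau$ is a standard gaussian variable independent of $Z'$.
Then
\[
\|D\bar f(x)v\|
=\sqrt{k}\,\big\|\E\big[\tau\big(f(x+Z)-f(x+Z')\big)\big]\big\|
\leq k^{(1-\alpha)/2}\,\E|\tau|^{1+\alpha}
\leq k^{(1-\alpha)/2}.
\]
Applying cotype to the partial derivatives, we get
\[
\frac1k\sum_{i=1}^k\|\partial_i\bar f(x)\|\leq Ck^{\nu}
\qquad\forall x\in\R^k,
\qquad\text{where}\quad
\nu:=\frac{1-\alpha}{2}-\frac1q.
\]
Average this over the cube $[0,\ell]^k$.
By Fubini's theorem, there are $i$ and $x$ for which $\|\bar f(x+\ell e_i)-\bar f(x)\|\leq C\ell k^\nu$.
Consequently,
\[
L^{-1}\ell^\alpha\leq2(2\log2k)^{\alpha/2}+C\ell k^\nu.
\]
Taking $\ell=\log k$ and $k\to\infty$ forces $\nu\geq0$, that is, $q\geq\frac{2}{1-\alpha}$.
\end{proof}

For Wasserstein spaces, the required universality is known.

\begin{proposition}[Theorem~1 in~\cite{ANN}]
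\label{prop.ann}
For every $p\in(1,\infty)$ and every finite metric space $(M,d)$, the space $(M,d^{1/p})$ embeds into $\mathcal{P}_p(\R^3)$ with distortion arbitrarily close to $1$.
\end{proposition}

By Lemma~\ref{lem.snowflake}, $\mathcal{P}_p(\R^3)$ has no bilipschitz embedding into a Banach space of cotype $q<\frac{2p}{p-1}$.
This matches Corollary~\ref{cor.wasserstein} when $p\leq2$.

Next, we prove an analogue of Proposition~\ref{prop.ann} for translations.
As in~\cite{DR}, we work with a larger abelian group before passing to $\Z$.

\begin{lemma}
\label{lem.shift}
For every finite metric space $(M,d)$, the space $(M,d^{1/2})$ embeds into $\ell^2(\Z)/\Z$ with distortion arbitrarily close to $1$.
\end{lemma}

\begin{proof}
We may assume $|M|\geq4$.
Let $\mathcal{E}$ be the edge set of the complete graph on $M$, oriented arbitrarily, with edge lengths $d_e$ and boundary map $\partial\colon\R^\mathcal{E}\to\R^M$.
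The image $T$ of $\ker\partial$ in $(\R/\Z)^\mathcal{E}$ is a torus.
Given distinct edges, each lies in a triangle that avoids the other.
Hence the coordinates $\theta_e$ of a Haar-random $\theta\in T$ are uniform and pairwise independent.

Let $\psi(t):=\operatorname{sign}(\sin2\pi t)$, which has mean zero and satisfies
\[
\int_0^1|\psi(t+t')-\psi(t)|^2\,dt=8\dist(t',\Z).
\]
Fix $o\in M$.
For each $x\in M$, choose $z^x\in\R^\mathcal{E}$ with $\partial z^x=\frac12(\delta_x-\delta_o)$, and define $\Phi_x\in L^2(T)$ by
\[
\Phi_x(\theta):=\sum_{e\in\mathcal{E}}\sqrt{d_e}\,\psi(\theta_e+z^x_e).
\]
By pairwise independence,
\[
\min_{\theta\in T}\|\Phi_x(\cdot+\theta)-\Phi_y\|^2
=8\min\Big\{\sum_ed_e|f_e|:f\in z^x-z^y+\ker\partial+\Z^\mathcal{E}\Big\}.
\]
We claim that this equals $4d(x,y)$.
Sending half a unit of flow along the edge between $x$ and $y$ gives the upper bound.
Conversely, every competitor satisfies $\partial f\in\frac12(\delta_x-\delta_y)+\Z^M$.
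For $0<t<d(x,y)$, the edges that leave the ball of radius $t$ about $x$ therefore carry total absolute flow at least $\frac12$.
Each edge $e$ leaves this ball for a set of radii of measure at most $d_e$, so integrating over $t$ gives $\sum_ed_e|f_e|\geq\frac12d(x,y)$.
This proves the claim.

It remains to pass from $T$ to $\Z$.
At an arbitrarily small cost in distortion, we may replace each $\Phi_x$ by a continuous function of mean zero.
Choose $\omega\in T$ that generates a dense subgroup, and define $\phi_x\in\ell^2(\Z)$ by $\phi_x(n):=k^{-1/2}\Phi_x(n\omega)$ for $1\leq n\leq k$ and $\phi_x(n):=0$ otherwise.
The multiples of $\omega$ equidistribute in $T$, uniformly in the starting point and uniformly over the compact family of continuous functions $\{\Phi_x(\cdot+\theta)\Phi_y:\theta\in T\}$.
Thus, as $k\to\infty$,
\[
\langle\phi_x(\cdot+m),\phi_y\rangle
=\Big(1-\frac{|m|}{k}\Big)_+\langle\Phi_x(\cdot+m\omega),\Phi_y\rangle+o(1)
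\]
uniformly in $m\in\Z$.
The maximum of $\langle\Phi_x(\cdot+\theta),\Phi_y\rangle$ over $\theta\in T$ is nonnegative because its average is zero.
It follows that $\sup_m\langle\phi_x(\cdot+m),\phi_y\rangle$ converges to this maximum.
Since also $\|\phi_x\|\to\|\Phi_x\|$, the distance between $[\phi_x]$ and $[\phi_y]$ converges to $\min_\theta\|\Phi_x(\cdot+\theta)-\Phi_y\|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main}(b)]
By Lemma~\ref{lem.snowflake}, it suffices to show that both spaces are $\frac12$-snowflake universal.
For $\ell^2(\Z)/\Z$, this is Lemma~\ref{lem.shift}.

For point clouds, we argue as in~\cite{CIM}.
Approximate the measures from Proposition~\ref{prop.ann} with $p=2$ by uniform measures on lists of $n$ points, for a common $n$.
Translate all of the lists into the positive orthant by a common vector, and pad them with zeros.
Any two of the resulting points have nonnegative inner product, so nothing is gained by matching points to padded zeros.
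By Birkhoff's theorem, the distances in $\ell^2(\mathbb{N};\R^3)\dslash S_\infty$ are then $\sqrt{n}$ times the Wasserstein distances.
\end{proof}

Our argument does not decide the endpoint, since~\eqref{eq.eta} requires strict inequality.
It also relies on the linear structure of the space being quotiented.
This leaves two questions.

\begin{problem}
Does every quotient of a Hilbert space by a group of isometries have a bilipschitz embedding into a Banach space of cotype exactly $4$?
Does Theorem~\ref{thm.main}(a) extend to all Alexandrov spaces of nonnegative curvature?
\end{problem}

\appendix

\section{Proof of Proposition~\ref{prop.flat}}

Suppose $f$ is Lipschitz and $A$-flat, and put $T_n(x,v):=2^n(f(x+2^{-n}v)-f(x))$.
With $w:=2^{-n-1}v$, we have
\[
|T_n(x,v)-T_{n+1}(x,v)|=2^n|\Delta_wf(x+w)|\leq A2^{-n\gamma}\|v\|^s.
\]
Hence $T(x,v):=\lim_nT_n(x,v)$ exists, $|T(x,v)|\leq\Lip(f)\|v\|$, and
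\begin{equation}
\label{eq.app1}
|f(x+v)-f(x)-T(x,v)|\lesssim A\|v\|^s.
\end{equation}
Next, for any $v,w\in E$, put $y:=x+\frac12(v+w)$.
Then
\begin{equation}
\label{eq.app2}
\begin{aligned}
|f(x+v+w)-f(x+v)-f(x+w)+f(x)|
&=|\Delta_{(v+w)/2}f(y)-\Delta_{(v-w)/2}f(y)|\\
&\leq2A(\|v\|+\|w\|)^s.
\end{aligned}
\end{equation}
Applying this to $2^{-n}v$ and $2^{-n}w$ and multiplying by $2^n$ shows that $T(x,\cdot)$ is additive.
It is therefore a bounded linear functional, and it equals $Df(x)$ by~\eqref{eq.app1}.
When $\|w\|=\|v\|$, combining~\eqref{eq.app1} and~\eqref{eq.app2} gives $|Df(x+v)w-Df(x)w|\lesssim A\|v\|^s$.
Thus, $|Df|_\gamma\lesssim A$.

The converse follows from the identity $\Delta_vf(x)=\int_0^1(Df(x+tv)-Df(x-tv))v\,dt$.

\end{document}
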